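\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tG}{\widetilde G}
\newcommand{\tH}{\widetilde H}
\newcommand{\tg}{\tilde g}
\newcommand{\tz}{\tilde z}
\newcommand{\tu}{\tilde u}
\newcommand{\texp}{\operatorname{\widetilde{\exp}}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Lift}{\operatorname{Lift}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Cent}{\operatorname{Cent}}
\newcommand{\Norm}{\operatorname{Norm}}
\newcommand{\ph}{\operatorname{ph}}
\newcommand{\sgn}{\operatorname{sgn}}
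\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\st}{\mathrm{st}}

\begin{document}

\title{Lifting and Endoscopy for Two-Fold Covers of Real Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

Adams and Herb lifted stable characters of a simply laced real
reductive group to genuine characters of a nonlinear two-fold cover.
We construct such a lifting for every two-fold cover $\tG$ of every
real reductive algebraic group $G$. It starts from a linear group whose
roots are rescaled roots of $G$, and we compute it on stable sums of
standard characters. We also construct endoscopic liftings. If $\tG$ is
nonlinear on each simple factor with more than one class of Cartan
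subgroups, their images span all genuine characters of $\tG$. For the
odd spin groups and $F_4$, as for the metaplectic group, the endoscopic
liftings cannot be omitted.

\section{Introduction}

Let $G$ be the real points of a connected reductive group, and
$p:\tG\to G$ a two-fold cover. The genuine representations of $\tG$ lie
outside the classical Langlands program. One way to bring them in is to
express their characters in terms of stable characters of linear
groups. For $GL(n)$ this idea is due to Flicker \cite{Fl} and to
Kazhdan and Patterson \cite{KP}; see \cite{AHu} for $GL(n,\R)$. Adams
\cite{A98} lifted stable characters of $SO(n+1,n)$ to $Mp(2n,\R)$.
Renard \cite{Re} completed this to a theory of endoscopy for
$Mp(2n,\R)$, and Li \cite{Li1,Li2} extended that theory to all local
fields of characteristic zero.

The most general result for real groups is that of Adams and Herb
\cite[Theorem 19.1 and Corollary 19.11]{AH}. They make three
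assumptions: $G$ has no factor of type $B_n$, $C_n$ $(n\ge2)$ or $F_4$;
the derived group is acceptable; and $\tG$ is nonlinear on every simple
factor which has a nonlinear cover. They predict that in general one
should lift from a real form of the dual group, and leave that case
open. Tsai \cite{Ts1,Ts2} has since computed lifts of the trivial
representation in their setting, and Tsai, Wong and Zhang \cite{TWZ}
have defined a lifting to the complex spin groups. To our knowledge no
lifting has been constructed for the nonlinear covers of $F_4$, or of
$Spin(a,b)$ with $a+b\ge7$ odd.

We remove all three assumptions. To each root $\alpha$ we attach an
integer $n_\alpha$. In the basic case it is $2$ if $\alpha$ is a long
root of a factor on which the cover is nonlinear, and $1$ otherwise. We
lift from a linear group $E$ with roots $\alpha/n_\alpha$. This is the
rescaling used to define the dual group of a cover; see \cite{We}. On a
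nonlinear factor it produces the dual root system, as predicted. For
each Cartan subgroup $H$ of $G$ there is a Cartan subgroup $H_E$ of $E$
and an isogeny $\phi:H_E\to H$. For regular $\tg$ lying over $H$ we put
\begin{equation}\label{e:intro}
\Lift(\Theta)(\tg)=c^{-1}\sum_{h\in H_E,\ \phi(h)=p(\tg)}
\Delta(h,\tg)\,\Theta(h).
\end{equation}
Here $c$ is an explicit constant. The transfer factor $\Delta$ is
genuine and conjugation invariant, and its absolute value is the ratio
$|D_E(h)|^{1/2}/|D(\tg)|^{1/2}$ of Weyl denominators.

\begin{theorem}[Theorem \ref{t:standard} and Corollary \ref{c:main}]
\label{t:A}
Let $\tG$ be any two-fold cover of any real reductive algebraic group
$G$. There are a group $E$ and a transfer factor $\Delta$ as above such
that \eqref{e:intro} takes every stable virtual character of $E$ to a
genuine virtual character of $\tG$, possibly $0$. The lift of a stable
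sum of standard characters is an explicit sum of standard characters,
multiplied by a sign and a power of $2$. Every genuine standard
character occurs in one of these sums.
\end{theorem}

Several isogenous groups can serve as $E$, and Proposition
\ref{p:exist} says exactly which. They include all the groups used in
\cite{AH}, and the group $SO(n+1,n)$ of \cite{A98}.

The next question is whether individual characters of $\tG$ can be
recovered. Suppose $z\in G$ is semisimple, and every root which is
nontrivial on $z$ is a short root of a nonlinear factor. Rescaling the
roots of the centralizer of $z$ gives another linear group $E$. We
define a lifting from this group to $\tG$, along the correspondence
$h\mapsto z\phi(h)$, and call it \emph{endoscopic}.

\begin{theorem}[Theorems \ref{t:standard} and \ref{t:inversion}]
\label{t:B}
Each endoscopic lifting takes stable sums of standard characters to
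explicit linear combinations of genuine standard characters. Assume
$\tG$ is nonlinear on every simple factor having more than one
conjugacy class of Cartan subalgebras. Then every genuine character of
$\tG$ is a linear combination of endoscopic lifts of stable characters.
\end{theorem}

The assumption holds for all the covers in \cite{AH}, and for every
nonlinear cover of a simple group. Some assumption is needed: for the
trivial cover of $SL(2,\R)$ all our lifts are stable. Such linear
factors are the subject of Shelstad's theory \cite{Sh2}, which we do not
reprove. We also do not treat transfer of orbital integrals.

The introduction to \cite{AH} expresses the belief that endoscopy for
nonlinear groups is peculiar to $Mp(2n,\R)$. Theorem \ref{t:B} shows
that it also exists for the odd spin groups and $F_4$, and Proposition
\ref{p:needed} shows that it is needed there.

The use of Hirai's matching conditions, and the normalizing constants,
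come from \cite{A98} and \cite{AH}. Positive systems adapted to a
Cayley transform, and inversion over a finite abelian group, are
devices of Shelstad \cite{Sh1,Sh2}. Inversion over the center of a
cover appears in \cite{A03} and in a remark in \cite[\S19]{AH}. Two new
points arise from short roots. The first is that the natural lift to
$\tG$ of $\beta^\vee(-1)$, for a short real root $\beta$, can change
sign under a Cayley transform. We show that a $\rho$-shift compensates
for this exactly (Lemma \ref{l:orth}). The second is that reflection in
a short noncompact root moves $z$ within its real conjugacy class, with
a sign in $\tG$ (Lemma \ref{l:reflect}). This sign cancels the jumps
across walls which do not belong to $E$.

Section \ref{s:notation} fixes notation, and Section \ref{s:data}
defines the groups $E$. Transfer factors and constants are the subject
of Sections \ref{s:transfer} and \ref{s:constants}, and lifting is
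defined in Section \ref{s:lifting}. In Sections \ref{s:hirai} and
\ref{s:eigen} we show that lifts are invariant eigendistributions.
Sections \ref{s:chars} and \ref{s:standard} compute them, and Section
\ref{s:inversion} inverts the result. Section \ref{s:example} discusses
the simple groups with two root lengths.

\section{Notation}
\label{s:notation}

Let $G(\C)$ be a connected reductive group defined over $\R$, with
complex conjugation $\sigma$ and real points $G$. Write
$\fg=\fg_d\oplus\fz$ for the decomposition of its Lie algebra into
derived algebra and center. A superscript $0$ denotes the topological
identity component. The real points of a simply connected semisimple
group are connected. Hence $G^0$ is the product of $\exp\fz$ and the
image of $G_{sc}$, the real points of the simply connected cover of the
derived group.

Let $p:\tG\to G$ be a central extension of Lie groups with kernel
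$\pm1$, and let $\texp$ be its exponential map. We write $g=p(\tg)$ and
$\tH=p^{-1}(H)$. The group $G$ acts on $\tG$ by conjugation. A function
$f$ is \emph{genuine} if $f(-\tg)=-f(\tg)$. For $U\in\fg$ we have
\begin{equation}\label{e:conj}
\texp(U)\,\tg\,\texp(-U)=
\begin{cases}\tg&\text{if }\Ad(g)U=U,\\
\texp(2U)\,\tg&\text{if }\Ad(g)U=-U.\end{cases}
\end{equation}

Let $H$ be a Cartan subgroup, with Lie algebra $\fh=\ft\oplus\fa$
(compact and split parts), and put $\fh_d=\fh\cap\fg_d$ and
$M=\Cent_G(\fa)$. We regard the cocharacter lattice $Y$ as a subgroup
of $\fh(\C)$, so that $\ker(\exp)=2\pi iY$. The map $y\mapsto y(-1)$
identifies $Y^\sigma/(1+\sigma)Y$ with $H/H^0$. Dually, $H^0$ is the
set where all $\sigma$-fixed algebraic characters are positive. We
write algebraic characters additively in the character lattice, and
multiplicatively as functions. Put
\[
Z_0(H)=p(Z(\tH))\supset H^0,\qquad d_H=[H:Z_0(H)]^{1/2}.
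\]

Let $\Phi$ be the roots and $W$ the Weyl group, and let $\Phi_i$ and
$W_i$ be the imaginary roots and their Weyl group. For $\beta\in\Phi_i$
put $\varepsilon_\beta=1$ if $\beta$ is compact, and
$\varepsilon_\beta=-1$ otherwise. The half sum of a set $P$ is written
$\rho(P)$. Let $W(G,H)$, $W(G^0,H)$ and $W(M,H)$ be the subgroups of
$W$ represented in $G$, $G^0$ and $M$. We apply \cite[Theorem 2.1]{Sh1}
to $G_{sc}$. It says that an isomorphism of Cartan subgroups which is
induced by $G(\C)$ and defined over $\R$ is an element of $W_i$
followed by a conjugation by $G^0$. In particular
\begin{equation}\label{e:weyl}
W^\sigma=W(G^0,H)\,W_i,\qquad G=G^0\Norm_G(H).
\end{equation}

\begin{lemma}\label{l:lattice}
Let $\sigma$ be an involution of a root system $\Sigma$, and let
$Q=\Z\Sigma$. Then $Q^\sigma=\Z\Sigma^\sigma+(1+\sigma)Q$, where
$\Sigma^\sigma$ is the set of fixed roots.
\end{lemma}

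\begin{proof}
Choose a linear form $\ell$ with $\ell\circ\sigma=-\ell$ which vanishes
on no root outside $\Sigma^\sigma$, and a base on which $\ell\ge0$. The
simple roots killed by $\ell$ form a base of $\Sigma^\sigma$. The
others give a basis of $Q/\Z\Sigma^\sigma$. The map $-\sigma$ preserves
the monoid generated by this basis, so it permutes the basis. In such a
lattice every $\sigma$-fixed vector is in the image of $1+\sigma$.
\end{proof}

A \emph{factor} is a simple ideal of $\fg_d$. It is \emph{nonlinear} if
the cover does not split over the corresponding factor of $G_{sc}$. As
in \cite{AH}, all roots are called long in the simply laced types and
in type $G_2$. An imaginary root $\alpha$ is \emph{metaplectic} if
$\texp(2\pi i\alpha^\vee)=-1$. A real root is metaplectic if its Cayley
transform is.

\begin{lemma}[{\cite{A04}; see also \cite[\S3]{AH}}]\label{l:meta}
A real or imaginary root is metaplectic if and only if it is long, is
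not compact, and belongs to a nonlinear factor. Every nonlinear factor
has such a root for some Cartan subgroup.
\end{lemma}

We call a root \emph{free} if it is a short root of a nonlinear factor.
By the lemma, a factor with free roots is $\mathfrak{sp}(2n,\R)$ with
$n\ge2$, or $\mathfrak{so}(a,b)$ with $a+b$ odd and $a,b\ge2$, or the
split form of $F_4$.

Let $\alpha$ be a real root, and let $U_\alpha$ be the image of
$\frac\pi2\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$
in the corresponding $\mathfrak{sl}(2,\R)$. Then $\exp U_\alpha$
represents $s_\alpha$. An element $g\in H$ with $\alpha(g)=-1$ inverts
$\texp(2U_\alpha)\in\tH$, which has order $4$ if $\alpha$ is
metaplectic. Therefore
\begin{equation}\label{e:positive}
\text{every real metaplectic root is positive on }Z_0(H).
\end{equation}

\section{Admissible Data and Cayley Transforms}
\label{s:data}

Fix a set $\cN$ of factors containing all the nonlinear ones. We allow
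it to contain other factors, provided they have no long real or long
noncompact imaginary roots for any Cartan subgroup. (This freedom only
serves to include the conventions of \cite{AH}.) Put $n_\alpha=2$ if
$\alpha$ is a long root of a factor in $\cN$, and $n_\alpha=1$
otherwise. Thus a real or noncompact imaginary root is metaplectic
exactly when $n_\alpha=2$. Set
\[
\alpha_E=\alpha/n_\alpha,\qquad \alpha_E^\vee=n_\alpha\alpha^\vee .
\]

An element $z$ of a Cartan subgroup is \emph{subcentral} if
$\alpha(z)=1$ for every root $\alpha$ which is not free. Twice a free
root is a sum of two long roots, so free roots take the values $\pm1$
on $z$. Let $L(\C)$ be the identity component of the centralizer of
$z$, with real points $L$ and roots $\Phi_L$. The coroots of the
non-free roots generate the coroot lattice of $G$. So the inverse image
of $L(\C)$ in $G_{sc}(\C)$ is semisimple and simply connected, and
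\begin{equation}\label{e:L0}
L\cap G^0=L^0 .
\end{equation}

Let $H$ be a Cartan subgroup of $L$. Let $Y_E\subset Y$ be a
$\sigma$-stable sublattice of finite index such that
$\alpha_E^\vee\in Y_E$ and $\alpha_E(Y_E)\subset\Z$ for all
$\alpha\in\Phi_L$. An example is the \emph{standard lattice}
\[
Y_E=\sum_{\alpha\in\Phi_L}\Z\alpha_E^\vee\ \oplus\ 2(Y\cap\fz(\C)),
\]
since $\langle\alpha,\beta^\vee\rangle$ is even for $\alpha$ long and
$\beta$ short. Any such $Y_E$ is stable under the Weyl group $W_L$ of
$\Phi_L$. Conjugation by $L(\C)$ therefore carries it unambiguously to
every Cartan subgroup $H$ of $L$, and it remains $\sigma$-stable. It
defines a real torus $H_E$, with Lie algebra $\fh$ and exponential map
$\exp_E$, and an isogeny $\phi:H_E\to H$.

Let $E(\C)$ be the reductive group with cocharacter lattice $Y_E$,
roots $\alpha_E$ and coroots $\alpha_E^\vee$ $(\alpha\in\Phi_L)$. Its
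Weyl group is $W_L$. Each $H_E(\C)$ comes with a conjugacy class of
embeddings into $E(\C)$, which we call admissible. Let $E$ be a real
form in which every $H_E$ has an admissible embedding defined over
$\R$. By \cite[Corollary 2.2]{Ko} we may always take the quasisplit
form whose Galois action on the based root datum comes from $L$.

A \emph{datum} is a triple $(\tz,Y_E,E)$ as above, with $p(\tz)=z$. It
is \emph{principal} if $\tz=1$. If it is not principal we require
$Y_E$ to be the standard lattice.

Fix a datum. For each Cartan subgroup $H$ of $L$ put
\[
\dot H=\{(h,\tu)\in H_E\times\tH\mid\phi(h)=u\},\qquad
\Exp X=(\exp_EX,\texp X)\quad(X\in\fh).
\]
We write $-1$ for $(1,-1)\in\dot H$. Define a set of algebraic
characters of $H_E$ by
\[
\Psi=\{\alpha_E\mid n_\alpha=2\}\cup(\Phi\smallsetminus\Phi_L).
\]
It is stable under $-1$, $\sigma$ and $W_L$. Let $\Psi_i$ be its set of
imaginary elements. The letter $P$ always denotes a set of
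representatives for $\Psi_i/\pm1$.

\begin{definition}\label{d:adm}
The datum is \emph{admissible} if for every Cartan subgroup $H$ of $L$:
\begin{itemize}
\item[(A1)] $\phi(H_E)\subset Z_0(H)$;
\item[(A2)] $\texp X=e^{\rho(P)(X)}$ for all $X\in\fh_d$ with
$\exp_EX=1$.
\end{itemize}
\end{definition}

Both sides of (A2) are $\pm1$, and the right side does not depend on
$P$. Condition (A1) implies that $\dot H$ is abelian.

Let $\alpha\in\Phi_L$ be a real root of $H$, and $J$ a Cayley transform
of $H$ by $\alpha$. We identify $H(\C)$ with $J(\C)$ by an element of
the complex root subgroup of $\alpha$. Then $\sigma_J=s_\alpha\sigma_H$,
and $\alpha$ is a noncompact imaginary root of $J$. The reflection
$s_\alpha$ is trivial on the kernel of $\alpha_E$. So the subgroups of
$\dot H$ and $\dot J$ defined by $\alpha_E=1$ are identified; call this
group $\dot S$. We have $\dot J=\dot S\cdot\Exp_J(i\R\alpha^\vee)$, and
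the intersection of the two factors is generated by
\[
m_\alpha=\Exp_J(\pi i\alpha_E^\vee)=(\alpha_E^\vee(-1),\tilde m_\alpha).
\]
If $n_\alpha=2$ then $\tilde m_\alpha=-1$. If $n_\alpha=1$, the root
homomorphism $SL(2,\R)\to G$ lifts uniquely to $\tG$, and
$\tilde m_\alpha$ is the image of $-I$. In both cases $m_\alpha^2=1$,
and $m_\alpha$ depends only on $H$ and $\pm\alpha$. In particular it is
fixed under conjugation by $H$.

The set $\Psi_i(H)$ consists of the elements of $\Psi_i(J)$ orthogonal
to $\alpha$. Given $P$ for $H$, put
\[
P_J=P\cup\{\psi\in\Psi_i(J)\mid\langle\psi,\alpha^\vee\rangle>0\}.
\]
The map $\psi\mapsto-s_\alpha\psi$ is an involution of
$P_J\smallsetminus P$. It has the single fixed point $\alpha_E$ if
$n_\alpha=2$, and none otherwise. Consequently
\begin{equation}\label{e:e}
\rho(P_J)=\rho(P)+\tfrac12e(H,\alpha)\,\alpha_E,\qquad
e(H,\alpha)=n_\alpha-1+\sum_{\{\psi,-s_\alpha\psi\}}
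\langle\psi,\alpha_E^\vee\rangle\in\Z,
\end{equation}
where the sum is over the orbits of size two. Equivalently
\begin{equation}\label{e:e2}
e(H,\alpha)=\frac14\sum_{\psi\in\Psi,\ \psi|_\fa\in\R\alpha}
|\langle\psi,\alpha_E^\vee\rangle| .
\end{equation}
The same pairing shows that $\langle\rho(P),\alpha_E^\vee\rangle\in\Z$
for every imaginary root $\alpha\in\Phi_L$ of any Cartan subgroup, and
every $P$.

\begin{lemma}\label{l:standardlattice}
It suffices to check {\rm(A2)} when $\Phi_L$ has no real roots. Every
datum with the standard lattice is admissible.
\end{lemma}

\begin{proof}
An element $X$ as in (A2) lies in $\ft$. It therefore lies in the Lie
algebra of any Cayley transform $J$, and $\rho(P_J)(X)=\rho(P)(X)$ by
\eqref{e:e}. This gives the first assertion.

Let $Y_E$ be standard. By Lemma \ref{l:lattice}, applied to the coroots
of $E$, the group $H_E$ is generated by its identity component, the
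elements $\alpha_E^\vee(-1)$ with $\alpha$ real, and the central torus
with cocharacter lattice $2(Y\cap\fz(\C))$. The image of this torus is
$\exp\fz$, and each $\tilde m_\alpha$ is central in $\tH$. This proves
(A1).

For (A2) assume that $\Phi_L$ has no real roots, so that $-\sigma$
preserves a base of $\Phi_L$. If $\alpha$ and $-\sigma\alpha$ are
distinct simple roots which are not orthogonal, their sum is an
imaginary root of the same length. So the lattice of elements $X$ is
generated by vectors of two kinds. The first is $2\pi i\alpha_E^\vee$
with $\alpha$ imaginary, and here both sides of (A2) are $1$. The
second is $2\pi i(\alpha_E^\vee-\sigma\alpha_E^\vee)$, with $\alpha$
and $-\sigma\alpha$ orthogonal simple roots. These roots define a
homomorphism $SL(2,\C)\to G$, which lifts to $\tG$, so $\texp X=1$.
Also $\rho(P)(X)=2\pi i\langle2\rho(P),\alpha_E^\vee\rangle\in2\pi i\Z$.
\end{proof}

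\begin{example}
Let $(\tG,G,\overline G)$ be an admissible triple in the sense of
\cite[\S3]{AH}, with $\overline G(\C)=G(\C)/C$. Take all factors for
$\cN$, and put $\tz=1$, $Y_E=2X_*(\overline H)$ and $E=\overline G$.
Then $\phi$ is the squaring map of \cite{AH}, where (A1) is proved. If
$\exp_EX=1$ then $\exp(X/2)\in C$, and (A2) is their condition that the
character $\zeta_2$ be trivial on this element. So the datum is
admissible.
\end{example}

\begin{example}
Let $\tG=Mp(2n,\R)$, $\tz=1$ and $Y_E=Y=\Z^n$, so that $E=SO(n+1,n)$.
The groups $\tH$ are abelian, which gives (A1). On the compact Cartan
subgroup take $P=\{e_1,\dots,e_n\}$. Both sides of (A2) equal $-1$ at
$X=2\pi ie_j$, so the datum is admissible.
\end{example}

\section{Transfer Factors}
\label{s:transfer}

\begin{definition}\label{d:family}
A \emph{compatible family} consists of an element $\mu\in i\fz^*$ and
genuine unitary characters $\Gamma_{H,P}$ of $\dot H$, one for each
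Cartan subgroup $H$ of $L$ and each $P$, such that:
\begin{itemize}
\item[(T1)] $d\Gamma_{H,P}=\mu-\rho(P)$;
\item[(T2)] $\Gamma_{H,P'}=\Gamma_{H,P}\prod_{\psi\in P\smallsetminus P'}\psi$;
\item[(T3)] the family is invariant under conjugation by $L$;
\item[(T4)] $\Gamma_{H,P}=\Gamma_{J,P_J}$ on $\dot S$, for every Cayley
transform by a real root of $L$.
\end{itemize}
\end{definition}

By (T1), (T4) and \eqref{e:e}, a compatible family satisfies
\begin{equation}\label{e:star}
\Gamma_{H,P}(m_\alpha)=(-1)^{e(H,\alpha)}\qquad(\alpha\in\Phi_L\text{ real}).
\end{equation}

\begin{proposition}\label{p:exist}
A compatible family exists if and only if the datum is admissible.
\end{proposition}

Necessity is immediate. Conjugation by an element of $H$ takes
$(h,\tu)$ to $(h,\pm\tu)$, so (T3) implies (A1). Evaluating
$\Gamma_{H,P}$ at $\Exp X=\pm1$ gives (A2). From now on we assume the
datum is admissible. We will construct the character on a maximally
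split Cartan subgroup and move it by Cayley transforms. We first check
that \eqref{e:star} survives this process.

\begin{lemma}\label{l:orth}
Let $\alpha,\beta\in\Phi_L$ be orthogonal real roots of $H$, and let
$J$ be the Cayley transform by $\alpha$. Write $m_\beta^H$ and
$m_\beta^J$ for the elements of $\dot S$ attached to $\beta$ as a root
of $H$ and of $J$. Then
\[
m_\beta^J=(-1)^{e(J,\beta)-e(H,\beta)}\,m_\beta^H .
\]
\end{lemma}

\begin{proof}
The first components agree. Let $\Pi$ be the plane spanned by $\alpha$
and $\beta$. By \eqref{e:e2}, $e(J,\beta)-e(H,\beta)$ is the sum of
$\frac14|\langle\psi,\beta_E^\vee\rangle|$ over those $\psi$ which have
$\psi|_\fa\in\Pi$ and are orthogonal to neither root. The group
$\langle-1,s_\alpha,s_\beta\rangle$ permutes the ones outside $\Pi$ in
orbits of size $8$, so they contribute an even integer. Let $d$ be the
contribution of those in $\Pi$.

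Suppose $\alpha$ and $\beta$ are strongly orthogonal. Then $\beta$ has
the same root subgroup for $H$ and $J$, so $m_\beta^J=m_\beta^H$. If
$\Phi\cap\Pi$ has type $A_1\times A_1$ then $d=0$. If it has type $B_2$
then $\beta$ is long. Either the short roots are not in $\Psi$ and
$d=0$, or they are free, $n_\beta=2$ and $d=2$. In type $G_2$, either
$\Psi\cap\Pi$ is empty, or $d$ is $2$ or $4$ according to the actual
length of $\beta$. So $d$ is even in every case.

Otherwise $\alpha$ and $\beta$ are short roots in a system of type
$B_2$, whose long roots are real. Suppose the factor is not nonlinear.
Then $\Psi\cap\Pi$ is empty. Both $\tilde m_\beta^H$ and
$\tilde m_\beta^J$ are the image of $\beta^\vee(-1)\in G_{sc}$ under
the splitting, so they agree.

Suppose finally that the factor is nonlinear. Then
$\Psi\cap\Pi=\{\frac12(\pm\alpha\pm\beta)\}$ and $d=1$. The roots in
$\Pi$ define a homomorphism $Sp(4,\R)\to G$. The elements
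$\tilde m_\alpha^H$ and $\tilde m_\beta^H$ lie over the image of $-I$,
so the connected group $Sp(4,\R)$ centralizes them. They are conjugate
under this group, hence equal. In the Cayley transform of $J$ by
$\beta$ we compute
\[
\tilde m_\alpha^H\,\tilde m_\beta^J=\texp(\pi i(\alpha^\vee+\beta^\vee))
=\texp(2\pi i(\alpha+\beta)^\vee)=-1,
\]
because the long roots of a compact Cartan subgroup of $Sp(4,\R)$ are
noncompact. Thus $\tilde m_\beta^J=-\tilde m_\beta^H$.
\end{proof}

Let $\Omega_H=\{y(-1)\mid y\in Y_E\cap\fa\}\subset H_E$, and let
$\dot\Omega_H$ be its inverse image in $\dot H$. Then
\begin{equation}\label{e:Omega}
\dot H=\dot\Omega_H\cdot\Exp\fh ,
\end{equation}
and imaginary characters are trivial on $\Omega_H$. Any two Cartan
subalgebras of $L$ containing $\fa$ are conjugate under its complex
centralizer. So an element of $L$ which carries $\fa$ into the split
part of another Cartan subgroup $H_1$ induces a map
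$\dot\Omega_H\to\dot\Omega_{H_1}$. The group $\Cent_L(\fa)$ acts
trivially on $\dot\Omega_H$. Indeed it is the product of its identity
component, which acts trivially by continuity, and a maximally split
Cartan subgroup, which acts trivially by (A1).

Let $H_s$ be a maximally split Cartan subgroup of $L$. Choose simple
restricted roots $a_1,\dots,a_r$ of $L$. A real root in $\Phi_L$ is
\emph{basic} if it is a positive multiple of some $a_k$. Fix $P$ for
$H_s$. A \emph{seed} is a genuine unitary character $\Gamma_s$ of
$\dot H_s$ whose differential is $-\rho(P)$ on $\fh_d$, and which
satisfies \eqref{e:star} for the basic roots.

\begin{lemma}\label{l:winv}
The restriction of a seed to $\dot\Omega_{H_s}$ is invariant under
$\Norm_L(\fa_s)$. A seed satisfies \eqref{e:star} for all real roots of
$L$.
\end{lemma}

\begin{proof}
It is enough to treat one representative $w$ of the reflection in each
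$a_k$. Let $\dot h=(h,\tu)\in\dot\Omega_{H_s}$.

Suppose there is a basic root $\alpha$ proportional to $a_k$, and take
$w=\exp U_\alpha$. By \eqref{e:conj}, $w\dot h=\dot h$ if
$\alpha_E(h)=1$, and $w\dot h=(-1)^{n_\alpha-1}m_\alpha\dot h$ if
$\alpha_E(h)=-1$. In the second case we must show that
$e(H_s,\alpha)\equiv n_\alpha-1\pmod2$. Each $\psi$ occurring in
\eqref{e:e} satisfies
$\psi+\sigma\psi=\langle\psi,\alpha_E^\vee\rangle\alpha_E$. The left
side takes the value $|\psi(h)|^2=1$ at $h$. So
$\langle\psi,\alpha_E^\vee\rangle$ is even, as required.

Suppose there is no such basic root, and let $\beta\in\Phi_L$ restrict
to $a_k$. Then $\beta+\sigma\beta\notin\Phi_L$. Also
$\beta-\sigma\beta\notin\Phi_L$, since $H_s$ is maximally split
\cite{Ar}. So $\beta$ and $\sigma\beta$ are orthogonal and define a
homomorphism $SL(2,\C)\to L$, which lifts to $\tG$. Let $w$ be the image
of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$; it
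represents $s_\beta s_{\sigma\beta}$. By \eqref{e:conj}, $w\dot h=\dot h$
if $\beta_E(h)=1$, and otherwise
\[
w\dot h=\dot h\,\Exp(\pi i(\beta_E^\vee-\sigma\beta_E^\vee)).
\]
So we must show that $\sum_{\psi\in P}\langle\psi,\beta_E^\vee\rangle$
is even. The involution $w$ permutes $\Psi_i/\pm1$ and preserves the
parity of the summands, so only its fixed points matter. If
$w\psi=\psi$ the summand is $0$. If $w\psi=-\psi$, then $\psi$ is
proportional to $\beta-\sigma\beta$. It is not proportional to a root
of $L$, for $s_{\sigma\beta}$ would take that root to a real root
proportional to $a_k$. So $\psi$ is a free root, whose line meets that
of $\beta$ at an angle $\pi/4$. Hence $\beta$ is long and $n_\beta=2$,
and the summand is even.

The representatives used normalize $H_s$, and the group they generate
moves every real root to a basic one. This gives the last assertion.
\end{proof}

\begin{lemma}\label{l:extend}
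Every seed extends to a compatible family.
\end{lemma}

\begin{proof}
Let $\mu$ be the restriction of $d\Gamma_s$ to $\fz$. Given $H$, choose
$x\in L$ with $\Ad(x)\fa\subset\fa_s$, and pull $\Gamma_s$ back to a
character $\gamma_H$ of $\dot\Omega_H$. By conjugacy of maximal split
tori in $\Cent_L(\fa)$, any other choice lies in
$\Norm_L(\fa_s)\,x\Cent_L(\fa)$. So $\gamma_H$ is independent of $x$,
by Lemma \ref{l:winv}. The $\gamma_H$ are therefore invariant under
$L$, and $\gamma_J$ is the restriction of $\gamma_H$ for every Cayley
transform $J$ of $H$.

We claim that $\gamma_H$ satisfies \eqref{e:star}, and extends to a
character $\Gamma_{H,P}$ with differential $\mu-\rho(P)$. If this holds
for one $P$, the formula in (T2) gives it for all. It holds for $H_s$.
Assume it for $H$, and let $J$ be a Cayley transform by $\alpha$. Put
\[
\Gamma_{J,P_J}\bigl(\dot s\,\Exp_J(it\alpha_E^\vee)\bigr)
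=\Gamma_{H,P}(\dot s)\,e^{-it\,e(H,\alpha)}\qquad(\dot s\in\dot S,\ t\in\R).
\]
This is well defined by \eqref{e:star}. It has the required
differential by \eqref{e:e}, and it extends $\gamma_J$. It satisfies
\eqref{e:star} by Lemma \ref{l:orth}. Every Cartan subgroup of $L$ is
conjugate to an iterated Cayley transform of $H_s$, so the claim
follows.

By \eqref{e:Omega} the extension $\Gamma_{H,P}$ is unique. This gives
(T2) and (T3). It also shows that the displayed formula holds for every
Cayley transform, which is (T4).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:exist}]
It remains to find a seed. Let $A\subset\dot H_s$ be the closed
subgroup generated by $-1$, $\Exp\fh_d$ and the $m_\alpha$ with
$\alpha$ basic. Since $\dot H_s$ is abelian, it is enough to show that
the prescribed values define a character of $A$. By (A2) they define a
character of $\pm\Exp\fh_d$.

Suppose $\alpha_E^\vee(-1)=\exp_EX$ with $X\in\fh_d$. Then $X\in\ft$.
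Apply (A2) to $X-\pi i\alpha_E^\vee$ in the Cayley transform by
$\alpha$. By \eqref{e:e} this gives
\[
m_\alpha=\bigl[(-1)^{e(H_s,\alpha)}e^{\rho(P)(X)}\bigr]\Exp X,
\]
where the bracket is $\pm1$. So \eqref{e:star} holds automatically for
such $\alpha$.

Assume first that the derived group of $E$ is simply connected, with
coroot lattice $Q$. It suffices to show that the nonzero classes of
basic coroots $\alpha_E^\vee$ in $Q^\sigma/(1+\sigma)Q$ are linearly
independent over $\Z/2\Z$. Let $\overline Q$ be the quotient of $Q$ by
the span of the imaginary coroots. The map
\[
Q^\sigma/(1+\sigma)Q\longrightarrow
\overline Q^\sigma/(1+\sigma)\overline Q
\]
is injective, because a $\sigma$-fixed sum of imaginary coroots is
zero. Choose a base of $\Phi_L$ compatible with the $a_k$. The
non-imaginary simple coroots form a basis of $\overline Q$ permuted by
$\sigma$, with one orbit for each $a_k$. A basic coroot belonging to
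$a_k$ maps into the span of the $k$th orbit. This proves independence.

In general replace $Y_E$ by $Q\oplus(Y_E\cap\fz(\C))$, and mark the
resulting objects with a prime. This smaller lattice is also
admissible, so it has a compatible family $\Gamma'$. The map $A'\to A$
is onto, and we must show that $\Gamma'$ is trivial on its kernel. An
element of the kernel has the form $(\zeta,1)$, where $\zeta$ is
central in the derived group of $E'$ and maps to $1$ in $E$. By (T4) we
may compute $\Gamma'(\zeta,1)$ on a Cartan subgroup for which $\Phi_L$
has no real roots. There Lemma \ref{l:lattice} gives
$\zeta=\exp_{E'}X$ with $X\in\fh_d$. Since $\exp_EX=1$, (A2) gives
$\Gamma'(\zeta,1)=e^{-\rho(P)(X)}\texp X=1$.
\end{proof}

Fix a compatible family. For $s\in\C^\times$ write $\ph(s)=s/|s|$.

\begin{definition}\label{d:delta}
Suppose $(h,\tu)\in\dot H$ and $\psi(h)\ne-1$ for all $\psi\in\Psi_i$.
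The \emph{normalized transfer factor} is
\[
\delta(h,\tu)=\Gamma_{H,P}(h,\tu)\prod_{\psi\in P}\ph(1+\psi(h)).
\]
For a principal datum and regular $\tg$ put
$\Delta(h,\tg)=\delta(h,\tg)\,|D_E(h)|^{1/2}|D(g)|^{-1/2}$.
\end{definition}

By (T2), $\delta$ is independent of $P$. It is genuine and
$L$-invariant, and has absolute value $1$. If $g=z\phi(h)$, then
\begin{equation}\label{e:roots}
\alpha(g)=\alpha_E(h)^{n_\alpha}\quad(\alpha\in\Phi_L),\qquad
\alpha(g)=-\alpha(h)\quad(\alpha\notin\Phi_L).
\end{equation}
So if $g$ is regular, then $h$ is regular in $E$ and $\delta(h,\tu)$ is
defined.

For an imaginary root $\alpha\in\Phi_L$ we have
$\Exp(2\pi i\alpha_E^\vee)=1$. So there is an automorphism $r_\alpha$
of $\dot H$, lying over $s_\alpha$, given by
\[
r_\alpha(\dot h)=\dot h\,\Exp(-it\alpha_E^\vee)
\qquad\text{if }\alpha_E(h)=e^{it}.
\]

\begin{lemma}\label{l:delta}
Wherever the terms are defined:
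\begin{enumerate}
\item $\delta(\dot h\Exp X)=e^{\mu(X)}\delta(\dot h)$ for small $X\in\fh$;
\item the factors $\delta$ for $H$ and for a Cayley transform $J$ agree
on $\dot S$;
\item $\delta\circ r_\alpha=\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (T1) and $\ph(1+e^{it})=\pm e^{it/2}$. On
$\dot S$ the characters $\psi$ and $-s_\alpha\psi$ are complex
conjugate and $\alpha_E=1$. So the product of the $1+\psi(h)$ over
$P_J\smallsetminus P$ is positive, and (2) follows from (T4). For (3),
$r_\alpha$ fixes $\dot\Omega_H$ pointwise and takes $\Exp X$ to
$\Exp(s_\alpha X)$. Hence
$\Gamma_{H,s_\alpha P}\circ r_\alpha=\Gamma_{H,P}$ by \eqref{e:Omega}.
\end{proof}

\section{Constants}
\label{s:constants}

For a Cartan subgroup $H$ of $L$ we put, following \cite[\S8]{AH},
\[
c(H)=\frac{|\ker(\phi:H_E\to H)|}{[Z_0(H):\phi(H_E)]\,d_H},\qquad
c=c(H_s),\qquad C(H)=c(H)/c .
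\]

\begin{proposition}\label{p:C}
$C(H)$ is an integer and a power of $2$.
\end{proposition}

\begin{proof}
For a homomorphism of abelian groups with finite kernel and cokernel
let $\iota=|\ker|/|\mathrm{coker}|$. This is multiplicative in short
exact sequences. Writing $\iota_H$ for its value on $\phi:H_E\to H$, we
have $c(H)=\iota_Hd_H$. It is enough to show that
$c(J)/c(H)\in\{1,2,4\}$ for a Cayley transform $J$ by $\alpha$.

Let $S$ be the kernel of $\alpha$, which is the same in $H$ and $J$,
and let $S_E$ be the kernel of $\alpha_E$. Let
$\epsilon,\epsilon_E\in\{1,2\}$ be the numbers of components of
$\alpha(H)$ and $\alpha_E(H_E)$. On the quotients by $S_E$ and $S$ the
map $\phi$ is $t\mapsto t^{n_\alpha}$. It has
$\iota=\epsilon_E/\epsilon$ for $H$, and $\iota=n_\alpha$ for $J$, where
the quotients are circles. Hence
$\iota_J/\iota_H=n_\alpha\epsilon/\epsilon_E$.

Commutators in $\tG$ define an alternating form on the $\Z/2\Z$-vector
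space $H/H^0$, and $d_H^2$ is the index of its radical. We have
$J=SJ^0$, while $SH^0$ has index $\epsilon$ in $H$. So $d_H/d_J$ is $1$
or $\epsilon$, and it is $1$ if $Z_0(H)\not\subset SH^0$. This proves
the claim unless $n_\alpha=1$ and $\epsilon_E=2$. In that case $\alpha$
takes a negative value on $\phi(H_E)\subset Z_0(H)$. Then $\epsilon=2$
and $d_H=d_J$, so $c(J)=c(H)$.
\end{proof}

\section{Lifting: Definition and Symmetries}
\label{s:lifting}

For a function $\Theta$ on the regular set of $\tG$ or $E$, we call
$F=|D|^{1/2}\Theta$ its \emph{normalization}. Let $\Theta$ be a stable
invariant eigendistribution on $E$, or a finite sum of such. Its
normalization pulls back to the regular set of each $H_E$. By
stability, the result does not depend on the admissible real embedding.

Let $\cO=G^0/L^0$. By \eqref{e:L0} this is a subset of $G(\C)/L(\C)$.
For $x\in\cO$ put $\tz_x=x\tz x^{-1}$ and $L_x=xLx^{-1}$. For a Cartan
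subgroup $H$ of $G$ let
\[
\cO_H=\{x\in\cO\mid H\subset L_x\}.
\]
This is contained in the set of fixed points of $H(\C)$ on
$G(\C)/L(\C)$, which is a single $W$-orbit. For $x\in\cO_H$ we
transport the objects attached to $x^{-1}Hx\subset L$ to $H$. We obtain
roots $\Phi_x$, a torus $H_x$ with an isogeny $\phi:H_x\to H$, a group
$\dot H_x$, characters $\Gamma_{x,P}$, a factor $\delta_x$, and a
function $F_x$ on $H_x$. By (T3) these depend only on the coset $x$.

\begin{definition}\label{d:lift}
For regular $\tg\in\tH$ put
\begin{equation}\label{e:F0}
F^0(\tg)=\sum_{x\in\cO_H}\ \sum_{h\in H_x,\ z_x\phi(h)=g}
\delta_x(h,\tz_x^{-1}\tg)\,F_x(h).
\end{equation}
This function is genuine and $G^0$-invariant. Define
\[
\Lift(\Theta)(\tg)=\frac{|D(g)|^{-1/2}}{c\,[G:G^0]}
\sum_{y\in G/G^0}F^0(y\tg y^{-1}).
\]
\end{definition}

For a principal datum $\cO$ is a point and $F^0$ is already
$G$-invariant, so this is \eqref{e:intro}.

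\begin{lemma}\label{l:reflect}
Let $x\in\cO_H$ and $\beta\in\Phi_i$. If $\beta\in\Phi_x$ then
$s_\beta x=x$. Otherwise $s_\beta x\in\cO_H$, and
\[
\tz_{s_\beta x}=\varepsilon_\beta\,\texp(\pi i\beta^\vee)\,\tz_x .
\]
\end{lemma}

\begin{proof}
We may assume that $x$ is the base point and $\beta\notin\Phi_L$. Then
$\beta$ is free and $\beta(z)=-1$. If $\beta$ is compact, represent
$s_\beta$ by $\exp U$, with $U$ off-diagonal in the corresponding
$\mathfrak{su}(2)$. Then $\Ad(z)U=-U$, and
$\texp(2U)=\texp(\pi i\beta^\vee)$ because $SU(2)$ is simply connected.
Now apply \eqref{e:conj}.

Let $\beta$ be noncompact. Take $\pm\beta$, the short roots $\gamma$
such that $\beta\pm\gamma$ are long roots, and all long roots in the
span of these. They form a closed $\sigma$-stable subsystem of type
$B_m$, where $m=n,2,4$ for a factor of type $B_n,C_n,F_4$ respectively.
The corresponding real subalgebra is $\mathfrak{so}(V)$, for a real
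quadratic space $V$ of dimension $2m+1$. Let $v$ span the zero weight
space, and scale the form so that $v$ is positive. The long roots of
the subsystem are $1$ on $z$ and the short roots are $-1$. So $\Ad(z)$
acts on $\mathfrak{so}(V)$ as conjugation by the reflection in $v$. The
weights $\pm\beta$ span a definite real plane $V_\beta$, which is
negative since $\beta$ is noncompact.

Both indices of $V$ are at least $2$. In type $B_n$ this follows from
the list after Lemma \ref{l:meta}. In type $C_n$ the subalgebra is the
symplectic algebra of a real subspace of dimension $4$, so it is
$\mathfrak{so}(3,2)$. In type $F_4$ a maximal compact subalgebra has
dimension $24$, so $V$ has no definite subspace of dimension $8$.

Hence there is a positive vector $v_1$ orthogonal to $v$ and $V_\beta$.
Let $U$ generate the rotations of the plane $\langle v,v_1\rangle$,
with period $2\pi$ in $SO(V)$. Both $\exp(\pi U)$ and a representative
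of $s_\beta$ take $v$ to $-v$. The stabilizer $Spin(2m,\C)$ of $v$ maps
into $L(\C)$, so $s_\beta x=\exp(\pi U)x\in\cO_H$. Since $\Ad(z)U=-U$,
\eqref{e:conj} gives $\tz_{s_\beta x}=\texp(2\pi U)\tz$.

The element $i\beta^\vee/2$ generates the rotations of $V_\beta$, with
the same period. Thus $U+i\beta^\vee/2=i\gamma^\vee$ for a long
imaginary root $\gamma$ of another Cartan subalgebra. This root is
noncompact, because the two planes have opposite signs. By Lemma
\ref{l:meta},
\[
\texp(2\pi U)\texp(\pi i\beta^\vee)=-1,\qquad\texp(2\pi i\beta^\vee)=1 .
\]
So $\texp(2\pi U)=-\texp(\pi i\beta^\vee)$.
\end{proof}

By the lemma and \eqref{e:weyl}, $W^\sigma$ acts on $\cO_H$. Each
$w\in W^\sigma$ induces an isomorphism $H_x\to H_{wx}$ over $\R$ which
respects admissible embeddings. Hence $F_{wx}\circ w=F_x$.

For an imaginary root $\beta\notin\Phi_x$ define an isomorphism
$r_\beta:\dot H_x\to\dot H_{s_\beta x}$ by
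\[
r_\beta(h,\tu)=(s_\beta h,\ \tu\,\texp(-it\beta^\vee))
\qquad\text{if }\beta(u)=e^{it}.
\]

\begin{lemma}\label{l:rbeta}
$\delta_{s_\beta x}\circ r_\beta=\delta_x$ for every imaginary root
$\beta$.
\end{lemma}

\begin{proof}
For $\beta\in\Phi_x$ this is Lemma \ref{l:delta}(3). Otherwise $z\ne1$
and the lattice is standard. As in Lemma \ref{l:standardlattice},
$\dot H_x$ is generated by $\Exp\fh$, the $m_\alpha$, and the inverse
image of the central torus. We check that
$\Gamma_{s_\beta x,s_\beta P}\circ r_\beta=\Gamma_{x,P}$ on each. On
$\Exp\fh$ use (T1). Since $s_\beta$ fixes $\fa$, the systems $\Phi_x$
and $\Phi_{s_\beta x}$ have the same real roots $\alpha$, with the same
$\tilde m_\alpha$ and $e(H,\alpha)$. So \eqref{e:star} applies to the
$m_\alpha$. The last subgroup is common to all the groups $\dot H_x$,
and is fixed pointwise by $r_\beta$ and by conjugation. By (T2)--(T4),
all the characters $\Gamma$ have the same restriction to it.
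\end{proof}

\section{Invariant Eigendistributions}
\label{s:hirai}

This section applies to both $\tG$ and $E$. For a positive system $R$
of $\Phi_i$ put
\[
b_R(g)=\prod_{\alpha\in R}\ph(1-\alpha(g)^{-1}).
\]
We use Hirai's theorem \cite{Hi}, in the form proved for groups of
Harish-Chandra's class in \cite[\S13 and Appendix]{AH}.

\begin{theorem}\label{t:hirai}
A class function on the regular set, with normalization $F$, is an
invariant eigendistribution with infinitesimal character $\lambda$ if
and only if the following hold for every Cartan subgroup $H$.
\begin{itemize}
\item[\rm(H1)] For $\tg\in\tH$ the function
$f(X)=e^{\rho(R)(X)}(b_RF)(\tg\texp X)$ extends analytically to the set
of $X\in\fh$ such that no real root equals $1$ at $g\exp X$. It is an
eigenfunction of $S(\fh(\C))^W$ with eigenvalue $\lambda$.
\item[\rm(H2)] Let $\alpha$ be a real root, with Cayley transform $J$.
If $\pm\alpha$ are the only roots equal to $1$ at $g\in H$, then
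\[
\lim_{t\to0^+}\frac d{dt}F(\tg\texp_H(t\alpha^\vee))
=\lim_{t\to0^+}\frac d{dt}F(\tg\texp_J(it\alpha^\vee)).
\]
\end{itemize}
\end{theorem}

In \cite{AH} there are three conditions (C1)--(C3), on the function
$\epsilon_r\Delta^0\Theta$. Choose positive roots with imaginary part
$R$ and $\sigma$-stable non-imaginary part. That function is then
$|e^{-\rho}|\,b_RF$, so (C1) and (C2) become (H1). Along the curve
$g\exp(t\alpha^\vee)$, $t\in\C$, the Weyl denominator is
$(e^t-e^{-t})\kappa(t)$, where $\kappa$ is even and holomorphic and
$\kappa(0)\ne0$. Both $\kappa$ and $|\kappa|$ are constant to first
order at $0$, so (C3) becomes (H2).

The next lemma is a form of Harish-Chandra's uniqueness theorem
\cite{HC}.

\begin{lemma}\label{l:unique}
Let $\Theta$ be an invariant eigendistribution with bounded
normalization, and with regular infinitesimal character
$\lambda\in i\fh^*$. If $\Theta$ vanishes on $\tH$ then $\Theta=0$.
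\end{lemma}

\begin{proof}
Suppose not. Among the Cartan subgroups on which $\Theta$ is nonzero
choose $H_1$ of minimal split rank, and take a nonzero function $f$ on
$\fh_1$ as in (H1). On each component of the complement of the real
walls $f=\sum c_\nu e^\nu$, where $\nu$ runs over a regular $W$-orbit.

Move the origin to a generic point of the wall of a real root $\alpha$.
By minimality and (H2), $\sum c_\nu\langle\nu,\alpha^\vee\rangle e^\nu$
vanishes on $\ker\alpha$. Two points of the orbit with the same
restriction to $\ker\alpha$ are equal or exchanged by $s_\alpha$, as one
sees from an invariant quadratic form. So $c_\nu=c_{s_\alpha\nu}$.
Since $f$ is $s_\alpha$-invariant, it has the same expression on both
sides of the wall.

Thus $f$ is a single bounded sum of exponentials on $\fh_1$, and some
$\nu$ lies in $i\fh_1^*$. Let $y\in G(\C)$ carry $(\fh(\C),\lambda)$ to
$(\fh_1(\C),\nu)$. Then $y^{-1}\sigma(y)$ fixes $\lambda$, so it lies in
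$H(\C)$. By the theorem quoted before \eqref{e:weyl}, $H_1$ is conjugate
to $H$. This is a contradiction.
\end{proof}

\section{Lifting of Eigendistributions}
\label{s:eigen}

Let $x\in\cO_H$. A positive system $R$ of $\Phi_i$ determines a positive
system $R_E$ of imaginary roots of $H_x$, and a set $P$: in each case
take the positive multiples of elements of $R$. If $g=z_x\phi(h)$, then
\eqref{e:roots} gives
\begin{equation}\label{e:b}
b_R(g)\,\delta_x(h,\tu)=\Gamma_{x,P}(h,\tu)\,b_{R_E}(h),\qquad
\rho(R)=\rho(R_E)+\rho(P).
\end{equation}

\begin{theorem}\label{t:eigen}
Let $\Theta$ be a stable invariant eigendistribution on $E$ with
infinitesimal character $\lambda$. Then $\Lift(\Theta)$ is an invariant
eigendistribution on $\tG$ with infinitesimal character $\lambda+\mu$.
\end{theorem}

\begin{proof}
It is enough to check (H1) and (H2) for $F^0$. Fix $\tg\in\tH$, not
necessarily regular. Then $F^0(\tg\texp X)$ is the sum of the terms
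\[
T_{x,h}(X)=\delta_x(\dot h\Exp X)\,F_x(h\exp_EX),\qquad
\dot h=(h,\tz_x^{-1}\tg),
\]
over the pairs $(x,h)$ with $z_x\phi(h)=g$. By \eqref{e:b} and (T1),
such a term contributes
\[
\Gamma_{x,P}(\dot h)\,e^{\mu(X)}\,e^{\rho(R_E)(X)}(b_{R_E}F_x)(h\exp_EX)
\]
to the function in (H1). By \eqref{e:roots} every real wall for $E$ is
a real wall for $G$, and $W_L\subset W$. So (H1) for $\Theta$ implies
(H1) for $F^0$.

Now let $\alpha$, $J$ and $\tg$ be as in (H2). On either Cartan
subgroup call $(x,h)$ \emph{singular} if $\alpha\in\Phi_x$ and
$\alpha_E(h)=1$. For singular pairs $L_x$ contains both $H$ and $J$,
and $\dot h\in\dot S$. So the singular pairs for $H$ and for $J$ are the
same. By \eqref{e:roots}, $\delta_x$ is defined at such an $\dot h$, and
$\pm\alpha_E$ are the only roots of $E$ equal to $1$ at $h$. By Lemma
\ref{l:delta}, $\delta_x$ has the same constant value on both curves in
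(H2), for $t$ near $0$. The torus $J_x$ embeds in $E$ as the Cayley
transform of $H_x$. Hence (H2) for $\Theta$ shows that the singular
pairs contribute equally to the two sides. We show that the remaining
pairs contribute $0$ to each side.

For a remaining pair $h$ is regular in $E$, and one of the following
holds:
\[
\text{(a)}\ \ \alpha\in\Phi_x,\ n_\alpha=2,\ \alpha_E(h)=-1;\qquad
\text{(b)}\ \ \alpha\notin\Phi_x,\ \alpha(h)=-1 .
\]

On $H$ each of these terms is analytic near $t=0$. The function
$F^0(\tg\texp(t\alpha^\vee))$ is even in $t$, by invariance under
$\exp U_\alpha$, and so is each singular term. The sum of the remaining
terms is therefore even and analytic, and its derivative at $0$
vanishes.

On $J$ write $T_{x,h}(t)$ for the value at $X=it\alpha^\vee$. Exactly
one factor $1+\psi$ in Definition \ref{d:delta} vanishes at $t=0$, so
$\sgn(t)T_{x,h}(t)$ is analytic near $0$. We claim that
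\[
(s_\alpha h,\ \tz_{s_\alpha x}^{-1}\tg)=-r_\alpha(\dot h).
\]
In case (a) this holds because $\texp(\pi i\alpha_E^\vee)=-1$. In case
(b) it is Lemma \ref{l:reflect}, since $\varepsilon_\alpha=-1$. So
$(x,h)\mapsto(s_\alpha x,s_\alpha h)$ permutes the remaining pairs. By
Lemma \ref{l:rbeta} and stability,
\[
T_{s_\alpha x,s_\alpha h}(t)=-T_{x,h}(-t).
\]
The sum $T(t)$ of the remaining terms is thus odd. Then $\sgn(t)T(t)$ is
even and analytic, and its derivative at $0$ vanishes.
\end{proof}

\section{Standard Characters}
\label{s:chars}

A \emph{parameter} for $\tG$ is a triple $(H,R,\chi)$. Here $R$ is a
positive system of $\Phi_i$, $\chi$ is a genuine character of $Z(\tH)$,
and $\lambda=d\chi+\rho(R)$ satisfies
$\langle\lambda,\alpha^\vee\rangle\ge0$ for $\alpha\in R$. When these
inequalities are strict we call the parameter \emph{strict}; it is then
a modified regular character in the sense of \cite[\S16]{AH}. Let
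$\Theta(H,R,\chi)$ be the character induced from the corresponding
relative discrete series, or limit of discrete series, of
$\widetilde M$. A limit may be zero. We extend $\chi$ by zero to $\tH$,
and let $q$ be the number of noncompact roots in $R$.

Call a sequence $(a_k)_{k\ge0}$ \emph{recurrent} if it satisfies a
linear recurrence with constant coefficients whose characteristic roots
are nonzero. This property is preserved by linear combinations, and by
multiplication by a geometric progression with nonzero ratio. A
recurrent sequence which vanishes for $k\ge1$ also vanishes at $k=0$.

We use the following standard facts; see \cite{HC}, \cite{Zu},
\cite[\S2]{Vo} and \cite[\S16]{AH}.

\begin{itemize}
\item[(S1)] $\Theta(H,R,\chi)$ has infinitesimal character $\lambda$,
and depends only on the $G$-conjugacy class of the parameter. It
vanishes on Cartan subgroups not conjugate into $M$. On $\tH$ its
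normalization is
\[
(-1)^qd_H\sum_{w\in W(G,H)}w\chi/b_{wR}.
\]
\item[(S2)] If the parameter is strict and $\chi$ is unitary, the
normalization is bounded.
\item[(S3)] At a fixed regular element, $\Theta(H,R,\chi e^\nu)$ is an
entire function of $\nu\in\fa(\C)^*$. If $\xi$ is an $R$-dominant
algebraic character of $H$, the values of $\Theta(H,R,\chi\xi^k)$ form
a recurrent sequence.
\item[(S4)] The $\Theta(H,R,\chi)$ span the genuine virtual characters.
\end{itemize}

The second part of (S3) holds because these characters belong to a
coherent family. The characteristic polynomial is
$\prod_{w\in W}(T-w\xi)$, whose coefficients are virtual
finite-dimensional characters, evaluated at the given element.

The same notation and facts apply to $E$. A parameter is then a triple
$(T,R_E,\Lambda)$, with $\Lambda$ a character of the Cartan subgroup
$T$. We have $d_T=1$, and write $q_E$ for $q$. Let
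$\Theta^{\st}(T,R_E,\Lambda)$ be the sum of the $\Theta(T,wR_E,w\Lambda)$
over the imaginary Weyl group of $T$, modulo left multiplication by the
elements realized in $E$. For strict parameters these sums are stable,
and every stable virtual character is an integral combination of them
(\cite[Lemma 5.2]{Sh1}, \cite[Lemmas 18.10 and 18.11]{ABV}; see
\cite[\S16]{AH}). By (S3) they are stable for all parameters. By (S1)
and \eqref{e:weyl}, the normalization of $\Theta^{\st}(T,R_E,\Lambda)$
on $T$ is
\begin{equation}\label{e:stable}
(-1)^{q_E}\sum_{w\in W_L^\sigma}w\Lambda/b_{wR_E}.
\end{equation}

\section{Lifting Standard Characters}
\label{s:standard}

Let $H$ be a Cartan subgroup of $L$. Embed $H_E$ in $E$, and let
$(H_E,R_E,\Lambda)$ be a parameter, with $\lambda=d\Lambda+\rho(R_E)$.
Choose a positive system $R$ of $\Phi_i$ which induces $R_E$ and makes
$\lambda$ weakly dominant. For a principal datum there is only one. Let
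$P$ be as in \eqref{e:b}.

For $w\in W^\sigma$, a subscript $w$ will refer to the image under $w$
of the base point of $\cO_H$. Let $\cC(w)$ be the set of genuine
characters $\chi$ of $Z(\tH)$ such that
\[
\chi(\tu)=\Gamma_{w,wP}(h,\tu)\,\Lambda(w^{-1}h)
\qquad\text{for all }(h,\tu)\in\dot H_w .
\]
This set is empty unless the right side is trivial on
$\ker\phi\times\{1\}$, in which case it has $[Z_0(H):\phi(H_E)]$
elements. Its members satisfy $d\chi+\rho(wR)=w\lambda+\mu$, so
$(H,wR,\chi)$ is a parameter.

\begin{theorem}\label{t:standard}
If $z\in Z_0(H)$, then
\begin{multline}\label{e:main}
\Lift\bigl(\Theta^{\st}(H_E,R_E,\Lambda)\bigr)\\
=\frac{(-1)^{q_E-q}\,C(H)}{|W(M,H)|}
\sum_{w\in W_i}\ \sum_{\chi\in\cC(w)}\chi(\tz_w)^{-1}\,\Theta(H,wR,\chi).
\end{multline}
If $z\notin Z_0(H)$ this lift is $0$. The lift of
$\Theta^{\st}(T,R_E,\Lambda)$ is also $0$ if $T$ is not conjugate to any
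$H_E$.
\end{theorem}

\begin{proof}
The Cartan subgroups of $E$ conjugate to some $H_E$ form a set closed
under Cayley transforms by real roots. By (S1), a character attached to
$T$ is supported on Cartan subgroups from which a conjugate of $T$ can
be reached by such transforms. This proves the last assertion.

We first prove the other assertions when $\Lambda$ is unitary and
$\lambda$ is regular for $G$. By Theorem \ref{t:eigen}, both sides are
invariant eigendistributions with infinitesimal character
$\lambda+\mu\in i\fh^*$. Their normalizations are bounded, by (S2) and
because $|\delta|=1$. By Lemma \ref{l:unique} it suffices to compare
them on $\tH$.

Let $x\in\cO_H$. The isomorphisms $H_E\to H_x$ over $\R$ which respect
admissible embeddings are the $w\in W^\sigma$ taking the base point to
$x$. If there are none, then $H_x$ and $H_E$ are not conjugate in $E$.
They have the same split rank, so $F_x=0$ by (S1). Otherwise $F_x$ is
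given by \eqref{e:stable}. Using \eqref{e:b} we obtain
\[
F^0(\tg)=(-1)^{q_E}\sum_{w\in W^\sigma}b_{wR}(g)^{-1}
\sum_{h\in H_w,\ z_w\phi(h)=g}
\Gamma_{w,wP}(h,\tz_w^{-1}\tg)\,\Lambda(w^{-1}h).
\]
By orthogonality of characters of $\ker\phi$ and of
$Z_0(H)/\phi(H_w)$, the inner sum is
\[
c(H)\,d_H\sum_{\chi\in\cC(w)}\chi(\tz_w^{-1}\tg).
\]

By \eqref{e:weyl}, on $\tH$ the average over $G/G^0$ in Definition
\ref{d:lift} is the average over $\Norm_G(H)/H^0$. It vanishes outside
$Z(\tH)$, since there $\tg$ is $H$-conjugate to $-\tg$. The group $W_i$
acts trivially on $H/H^0$, so $W^\sigma$ preserves $Z_0(H)$. If
$z\notin Z_0(H)$, then $F^0$ vanishes on $Z(\tH)$, and the average is
$0$.

Suppose $z\in Z_0(H)$. By (S1) the average of $d_H\chi/b_{wR}$ is the
normalization of $(-1)^q|W(G,H)|^{-1}\Theta(H,wR,\chi)$. So on $\tH$ the
lift equals
\[
\frac{(-1)^{q_E-q}\,C(H)}{|W(G,H)|}
\sum_{w\in W^\sigma}\ \sum_{\chi\in\cC(w)}\chi(\tz_w)^{-1}\,\Theta(H,wR,\chi).
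\]
The sum over $\chi$ depends only on the coset $W(G^0,H)w$. By
\eqref{e:weyl} we may replace $W^\sigma$ by $W_i$, at the cost of the
factor $|W^\sigma|/|W_i|=|W(G,H)|/|W(M,H)|$. This is \eqref{e:main}.

Next assume only that $\lambda$ is regular for $\Phi_i$. Twisting
$\Lambda$ by $e^\nu$ twists each $\cC(w)$, $w\in W_i$, by $e^\nu$. At a
fixed regular element both sides are entire in $\nu$. They agree on a
dense subset of the real affine space of $\nu$ for which $\Lambda e^\nu$
is unitary. So they agree for all $\nu$.

In general let $\xi=2\rho(R)$, and replace $\Lambda$ by
$\Lambda\cdot(\xi\circ\phi)^k$. This multiplies $\cC(w)$ by $(w\xi)^k$.
At a fixed regular element both sides are recurrent sequences, by (S3).
They agree for $k\ge1$ by the previous case, hence also for $k=0$.
\end{proof}

\begin{corollary}\label{c:main}
For an admissible principal datum,
\[
\Lift\bigl(\Theta^{\st}(H_E,R_E,\Lambda)\bigr)
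=(-1)^{q_E-q}\,C(H)\sum_{w\in W(M,H)\backslash W_i}\ \sum_{\chi\in\cC(w)}
\Theta(H,wR,\chi).
\]
The lift of every stable virtual character of $E$ is a genuine virtual
character of $\tG$, with integral coefficients. Every parameter for
$\tG$ occurs in one of these sums.
\end{corollary}

\begin{proof}
Here $\tz_w=1$. By (T3), the sum over $\chi$ in \eqref{e:main} depends
only on $W(M,H)w$, which gives the formula. Integrality follows from
Proposition \ref{p:C}. Given $(H,R,\chi)$, the character
$\chi/\Gamma_{H,P}$ of $\dot H$ is trivial on $-1$. It descends to a
character $\Lambda$ of $H_E$, and then $\chi\in\cC(1)$.
\end{proof}

With Lemma \ref{l:standardlattice} and Proposition \ref{p:exist}, this
proves Theorem \ref{t:A}.

\section{Inversion}
\label{s:inversion}

In this section we assume that every factor with more than one
conjugacy class of Cartan subalgebras is nonlinear. Equivalently, every
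real or noncompact imaginary root belongs to a nonlinear factor.

Fix a parameter $(H,R,\chi_1)$. Let $\cZ$ be the group of subcentral
elements of $Z_0(H)$. It contains $\exp\fz$ with finite index, and its
inverse image $\widetilde\cZ$ is abelian.

\begin{lemma}\label{l:Z0}
$Z_0(H)=\cZ H^0$.
\end{lemma}

\begin{proof}
The non-free roots form a $\sigma$-stable root system $\Sigma$, whose
real roots are metaplectic. Let $T$ be the real torus with character
lattice $\Z\Sigma$, and let $g\in Z_0(H)$. By \eqref{e:positive} and
Lemma \ref{l:lattice}, every $\sigma$-fixed element of $\Z\Sigma$ is
positive at $g$. So the image of $g$ in $T$ lies in $T^0$, which is the
image of $H^0$. The kernel of $H\to T$ consists of the subcentral
elements.
\end{proof}

For $\tz\in\widetilde\cZ$ and $w\in W_i$ write $w*\tz=\tz_w$. By Lemma
\ref{l:reflect} this is an action of $W_i$, given by
\begin{equation}\label{e:action}
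s_\beta*\tz=\begin{cases}\tz&\text{if }\beta(z)=1,\\
\varepsilon_\beta\texp(\pi i\beta^\vee)\,\tz&\text{if }\beta(z)=-1.\end{cases}
\end{equation}
The second case occurs only for free $\beta$, and then
$\texp(\pi i\beta^\vee)^2=1$. So $W_i$ acts by automorphisms of
$\widetilde\cZ$, and these fix $p^{-1}(\exp\fz)$ pointwise.

\begin{lemma}\label{l:separate}
Let $w\in W_i$, and let $\chi$ be a genuine character of $Z(\tH)$ with
$d\chi=w\,d\chi_1$. Suppose $\chi(w*\tz)=\chi_1(\tz)$ for all
$\tz\in\widetilde\cZ$. Then $(H,wR,\chi)$ is $G^0$-conjugate to
$(H,R,\chi_1)$.
\end{lemma}

\begin{proof}
Let $Q$ be the coroot lattice of the nonlinear factors. Let $B$ be the
$W$-invariant form on $Q$ for which the shortest coroots of each factor
have square length $2$. It is $\sigma$-invariant. For roots of these
factors $B(\alpha^\vee,y)=k_\alpha\alpha(y)$, where $k_\alpha=2$ if
$\alpha$ is free and $k_\alpha\in\{1,3\}$ otherwise. Let $Q^*$ be the
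lattice dual to $Q$ under $B$.

Choose $y_0$ in the rational span of the imaginary coroots of these
factors, such that $\beta(y_0)\in\Z$ and
$(-1)^{\beta(y_0)}=\varepsilon_\beta$ for all $\beta\in\Phi_i$. This is
possible because the imaginary roots of the other factors are compact.
Put $y=w^{-1}y_0-y_0$. Then $y\in Q$ and $\sigma y=-y$.

Let $\omega\in3Q^*$ satisfy $\sigma\omega=-\omega$. The non-free roots
are integral on $\omega$, so $\tz=\texp(2\pi i\omega)\in\widetilde\cZ$.
We claim that for all $v\in W_i$
\begin{equation}\label{e:pairing}
v*\tz=(-1)^{B(y_0,\,v\omega-\omega)}\,\texp(2\pi i\,v\omega).
\end{equation}
The formula is compatible with composition, so we may take $v=s_\beta$
with $\beta$ in a nonlinear factor. The sign is then
$\varepsilon_\beta^{k_\beta\beta(\omega)}$, and
\[
\texp(2\pi i\,s_\beta\omega)=\tz\,\texp(-2\pi i\beta(\omega)\beta^\vee).
\]
If $\beta$ is not free, then $k_\beta$ is odd and
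$\texp(2\pi i\beta^\vee)=\varepsilon_\beta$, so the right side of
\eqref{e:pairing} is $\tz$. If $\beta$ is free, it is
$\tz\,(\varepsilon_\beta\texp(\pi i\beta^\vee))^{2\beta(\omega)}$. Both
agree with \eqref{e:action}.

By \eqref{e:pairing}, $\chi(w*\tz)=(-1)^{B(y,\omega)}\chi_1(\tz)$, so
$B(y,\omega)$ is even. Since $3$ is odd, $y$ pairs evenly with the whole
$(-1)$-eigenlattice of $\sigma$ in $Q^*$. The dual of that lattice is
the projection $\frac12(1-\sigma)Q$. Hence $y=(1-\sigma)y_1$ for some
$y_1\in Q$.

Consider the subgroup of $G_{sc}(\C)$ generated by the imaginary root
subgroups. On it, $\sigma$ followed by conjugation by $\exp(\pi iy_0)$
defines a compact real form. Represent $w$ by an element $n$ of this
compact form. Then $n^{-1}\sigma(n)=y(-1)$, so $n_1=n\,y_1(-1)$ is fixed
by $\sigma$. Thus $n_1\in G_{sc}$, and $w*\tz=n_1\tz n_1^{-1}$ for all
$\tz\in\widetilde\cZ$. The characters $n_1\chi_1$ and $\chi$ agree on
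$\widetilde\cZ$ and have the same differential. By Lemma \ref{l:Z0} they
are equal.
\end{proof}

For each $\tz\in\widetilde\cZ$ take a datum $(\tz,Y_E,E)$ with the
standard lattice, and a compatible family. Write $\Lift_{\tz}$ for the
resulting lifting. With $R_E$ and $P$ determined by $R$, define a stable
distribution on $E$ by
\[
\Theta_{\tz}=\frac{(-1)^{q_E-q}\,|W(M,H)|}{C(H)}
\sum_\Lambda\Theta^{\st}(H_E,R_E,\Lambda).
\]
The sum is over the finitely many characters $\Lambda$ of $H_E$ with
$d\Lambda=d\chi_1+\rho(P)-\mu$.

\begin{theorem}\label{t:inversion}
There is a positive integer $N$ such that
\[
N\,\Theta(H,R,\chi_1)=\sum_{\tz}\chi_1(\tz)\,\Lift_{\tz}(\Theta_{\tz}),
\]
where $\tz$ runs over representatives for
$\widetilde\cZ/p^{-1}(\exp\fz)$. Consequently the lifts of stable
characters span the same complex vector space as the genuine characters
of $\tG$.
\end{theorem}

\begin{proof}
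Let $w\in W_i$. A genuine character $\chi$ with $d\chi=w\,d\chi_1$ lies
in $\cC(w)$ for exactly one of the $\Lambda$, namely the one with
$w\Lambda=\chi/\Gamma_{w,wP}$. No other $\chi$ occurs. So Theorem
\ref{t:standard} gives
\[
\Lift_{\tz}(\Theta_{\tz})=\sum_{w\in W_i}\ \sum_{d\chi=w\,d\chi_1}
\chi(w*\tz)^{-1}\,\Theta(H,wR,\chi).
\]
For each pair $(w,\chi)$, the function
$\tz\mapsto\chi_1(\tz)\chi(w*\tz)^{-1}$ is a character of the finite
group $\widetilde\cZ/p^{-1}(\exp\fz)$. Summing over this group removes
the pairs for which the character is nontrivial. By Lemma
\ref{l:separate}, each remaining pair has
$\Theta(H,wR,\chi)=\Theta(H,R,\chi_1)$, and $(1,\chi_1)$ is such a pair.
This proves the formula. The last assertion follows from (S4) and
Theorem \ref{t:standard}.
\end{proof}

This completes the proof of Theorem \ref{t:B}.

\section{Example: Simple Groups with Two Root Lengths}
\label{s:example}

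Let $G(\C)$ be simple and simply connected of type $B_n$, $C_n$
$(n\ge2)$ or $F_4$, and let $\tG$ be nonlinear. For the standard lattice
we may take $E$ as follows. Here $a,b\ge1$ and $a+b=n$.
\[
{\small
\begin{array}{l|l|l}
G&z\text{ central}&z\text{ not central}\\ \hline
Sp(2n,\R)&Spin(n+1,n)&Spin(a+1,a)\times Spin(b+1,b)\\
Spin(2a,2b+1)&Sp(2n,\R)&Spin(2a,2b)\\
F_4\text{ split}&F_4\text{ split}&Sp(8,\R)
\end{array}}
\]
In the last column $L$ is $Sp(2a,\R)\times Sp(2b,\R)$, $Spin(2a,2b)$ and
$Spin(5,4)$, respectively. Up to isogeny the first row gives the
endoscopic groups of \cite{Li1}.

\begin{proposition}\label{p:needed}
For these groups, no genuine discrete series character of $\tG$ is a
linear combination of principal lifts and their translates by $Z(\tG)$.
\end{proposition}

\begin{proof}
Each of these groups has a compact Cartan subgroup $H$ with a short
noncompact root $\beta$. Since $\beta$ is not metaplectic, $s_\beta$
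lifts to the automorphism $\tg\mapsto\tg\texp(-it\beta^\vee)$ of $\tH$,
where $\beta(g)=e^{it}$. This automorphism fixes $Z(\tG)$ pointwise. By
Lemma \ref{l:delta}(3) and stability, it preserves the restriction to
$\tH$ of every principal lift, and hence of every central translate of
one.

On the other hand, by (S1) the exponents of a discrete series character
on $\tH$ form a single regular orbit of $W(G,H)$. As $G$ is connected,
$W(G,H)$ is the Weyl group of the compact roots, and does not contain
$s_\beta$. So this orbit is not stable under $s_\beta$.
\end{proof}

\end{document}
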